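# A Chvátal–Erdős theorem for digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let α(D) be the largest size of a vertex set spanning no arc of the digraph D. We prove that every strongly Ca⁴-connected digraph with α(D) ≤ a has a directed Hamilton cycle, where C is an absolute constant. This answers a question discussed by Jackson and Ordaz and restated by Kühn and Osthus, namely whether any function of a suffices. In fact such a digraph has directed cycles of every length from 2a+1 to its order, and the value 2a+1 is best possible.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs; 2-cycles are allowed. Paths and cycles are directed unless stated otherwise. A digraph is *κ-strong* if it has more than κ vertices and remains strongly connected whenever fewer than κ vertices are deleted.

Chvátal and Erdős [4] proved that a graph on at least three vertices is Hamiltonian if its connectivity is at least its independence number. For a digraph D there are two standard versions of the independence number:

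- α(D), also written α₀(D), is the largest size of a set spanning no arc;
- α₂(D) is the largest size of a set spanning no 2-cycle.

For i ∈ {0,2}, let fᵢ(a) be the least κ such that every κ-strong digraph with αᵢ(D) ≤ a is Hamiltonian. The following question is discussed in the 1990 survey of Jackson and Ordaz [9]. Kühn and Osthus [11, Section 2.4] state it as a basic open problem.

**Question.** Is f₀(a) finite for every a?

### Previous results

Camion's theorem [2] gives f₀(1) = 1. To my knowledge, finiteness was not known for any a ≥ 2. Chen and Manalastas [3] proved that strong digraphs with α(D) ≤ 2 have a Hamilton *path*.

Much more is known under the stronger hypothesis α₂(D) ≤ a. Jackson [8] proved f₂(a) ≤ 2ᵃ(a+2)!, and Ai and Shi [1] proved f₂(a) ≤ 12000a². Li and Ning [12] proved f₂(a) = O(a(log a)⁴/(log log a)²). They also showed that no connectivity bound linear in α₂ forces cycles of all lengths. These upper bounds rely on the undirected graph formed by the 2-cycles. They say nothing about oriented graphs, for which α₂(D) is the number of vertices.

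### New results

**Theorem 1.** There is an absolute constant C such that the following holds for every integer a ≥ 1. Every Ca⁴-strong digraph D on n vertices with α(D) ≤ a contains a cycle of every length ℓ with 2a+1 ≤ ℓ ≤ n. In particular, f₀(a) ≤ Ca⁴.

No connectivity assumption allows 2a+1 to be lowered. Replace each vertex of a directed (2a+1)-cycle by a transitive tournament on t vertices, and each arc by all arcs from one tournament to the next. The result is t-strong, has independence number a, and has no cycle shorter than 2a+1.

**Corollary 2.**

1. If D is 17Ca⁴-strong and α(D) ≤ a, then D has a Hamilton path from any vertex to any other vertex.
2. If D is Ca⁴-strong and α₂(D) ≤ a, then D has cycles of all lengths from 2 to |V(D)|.

I do not claim that the exponent 4 is optimal.

### Method

Our treatment of the shorter cycles adapts an idea of Draganić, Munhá Correia and Sudakov [5], from their work on pancyclicity of undirected graphs. They use the independence bound to find pieces that can be traversed in two ways, namely edges with an attached triangle. They close these pieces into a short cycle by Menger's theorem, and decide only at the end how to traverse each piece.

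The full proof uses three directed pieces that can be traversed in more than one way.

- *Switches* merge cycles. A connected system of switches lets us ignore how Menger's theorem pairs up terminals.
- *Antidirected paths* act as arcs that can be turned on or off without changing which vertices are covered.
- *Fans*, the direct analogue of the attached triangles, adjust the length.

In Section 3 we build short switch systems and antidirected paths between arbitrary vertices, by moving between many parallel undirected paths. In Section 4 we assemble them into an absorber, using a matching template in the manner of Montgomery [13]. In Section 5 we combine the absorber with dominating sets and the Gallai–Milgram theorem. Kühn, Lapinskas, Osthus and Patel [10] used a combination of this kind for tournaments. Section 6 treats the shorter cycles.

## 2. Preliminaries

Throughout, D is a κ-strong digraph with vertex set V, where |V| = n and α(D) ≤ a. We write N⁺(v) and N⁻(v) for the out- and in-neighbourhoods of v, and N⁺[v] and N⁻[v] for these sets with v added. A statement involving N^± is asserted for both signs. A *weighting* is a function w: V → [0,∞), and w(S) is its sum over S. Constants in O(·) are absolute.

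We use the following known results.

- **Menger's theorem.** In a κ-strong digraph, all in- and out-degrees are at least κ, and there are κ internally disjoint paths from any vertex to any other. If A and B are disjoint sets of size m ≤ κ, there are m disjoint paths from A to B.
- **Gallai–Milgram [6].** Every S ⊆ V can be partitioned into at most a paths. In particular, D[S] has a path on at least |S|/a vertices.
- **Motzkin–Straus [14].** If G is a graph on S with independence number at most a, and μ: S → [0,∞), then
$$\sum_{v\in S}\mu(v)^2+2\sum_{uv\in E(G)}\mu(u)\mu(v)\ge \mu(S)^2/a.$$
- **Superconcentrators [15, 16].** For every N ≥ 1 there is a digraph with O(N) vertices and arcs, with disjoint sets of N *inputs* and N *outputs*, in which there are s disjoint paths from any s inputs to any s outputs, for every s ≤ N.

We also use linear programming duality and the integrality of minimum-cost flows. Finally, we use the Chernoff bound P(ξ ≤ Eξ/2) ≤ exp(−Eξ/8) for a sum ξ of independent indicator variables.

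A *switch* consists of four distinct vertices x, x′, y, y′ and the four arcs xy, xy′, x′y, x′y′. Its *tails* are x and x′, and its *heads* are y and y′. A *fan* (u,M,v) consists of distinct vertices u, v and a set M ⊆ N⁺(u) ∩ N⁻(v).

**Lemma 3.** Let S ⊆ V.

1. There is f: S → [0,1] with f(S) ≤ 4a and f(N^±[v] ∩ S) ≥ 1 for all v ∈ S.
2. If |S| ≥ 16a², then D[S] contains a switch.
3. If |S| ≥ 32a, then D[S] contains a fan (u,M,v) with |M| ≥ |S|/(2¹⁰a²).

Part 1 is the fractional domination bound of Harutyunyan, Le, Newman and Thomassé [7], applied in both directions.

*Proof.* All neighbourhoods and degrees are taken in D[S].

(1) Suppose μ ≥ 0 satisfies μ(N⁺[z]) ≤ 1 for all z ∈ S. By Motzkin–Straus,
$$\mu(S)\ge\sum_z\mu(z)\,\mu(N^+[z])\ge \mu(S)^2/(2a),$$
so μ(S) ≤ 2a. By duality there is g ≥ 0 with g(S) ≤ 2a and g(N⁻[v]) ≥ 1 for all v. Symmetrically, there is such a function g′ for N⁺. Take f = min(1, g+g′).

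(2) Motzkin–Straus with μ ≡ 1 gives the following fact:

(∗) every set of N vertices spans at least N(N/a−1)/2 arcs.

We may assume |S| = N = 16a². The average in-degree is then at least 7a. By convexity,
$$\sum_{y\in S}\binom{|N^-(y)|}{2}\ge N\binom{7a}{2}>\binom N2 .$$
So some two vertices have two common out-neighbours.

(3) Put d = |S|/(16a) ≥ 2. By (∗), fewer than a(2d+1) ≤ 3|S|/16 vertices have in-degree less than d. The same holds for out-degree. So at least |S|/2 vertices have both degrees at least d. Hence there are at least |S|d(d−1)/2 ≥ |S|³/(2¹⁰a²) paths with two arcs. Averaging over their ordered pairs of ends gives the fan. ∎

## 3. Short connections

An *oriented path* is a sequence of distinct vertices together with one arc, in either direction, between each two consecutive vertices. It is *antidirected* if, at each internal vertex, its two arcs both enter or both leave.

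A *block* is a single arc or a switch. A *lock* is a weakly connected subdigraph of D whose arcs are partitioned into blocks, so that every vertex is a tail in at most one block and a head in at most one block. A single vertex counts as a lock. Each block has equally many heads and tails. Therefore:

(†) a lock has equally many vertices of in-degree zero and of out-degree zero.

**Lemma 4.** Let x, y be distinct vertices of a set F ⊆ V, and suppose κ ≥ |F| + 130a³. Then D contains each of the following:

1. an antidirected path from x to y whose first arc leaves x and whose last arc enters y;
2. a lock containing x and y, in which each of x and y has out-degree one and in-degree zero.

Each can be chosen to have at most 8a vertices other than x and y, none of them in F.

*Proof.* Put m = 64a³+1. Choose disjoint m-sets A and B outside F with A ⊆ N⁺(x). For (1) choose B ⊆ N⁻(y), and for (2) choose B ⊆ N⁺(y). By Menger's theorem, D−F has m disjoint paths from A to B.

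Replace each of these by a shortest path with the same ends in the underlying undirected graph induced on its vertex set. The new path is induced, so it has at most 2a vertices. Choose an arc for each of its edges, and attach x and y. We obtain internally disjoint oriented paths
$$x=v_{i,0},\ v_{i,1},\ \dots,\ v_{i,l_i},\ v_{i,l_i+1}=y\qquad(1\le i\le m),$$
with lᵢ ≤ 2a. Let e_{i,j} be the chosen arc between v_{i,j} and v_{i,j+1}. Each first arc leaves x. Each last arc enters y in case (1) and leaves y in case (2). For j ≥ 1, define the *layer* Lⱼ = {v_{i,j} : lᵢ ≥ j}. The layers are pairwise disjoint and avoid F.

For j = 0, 1, … we construct a set Iⱼ of at least m − 32a²j indices, each satisfying lᵢ ≥ j. For each i ∈ Iⱼ we also construct a subdigraph R_{i,j} such that:

- R_{i,j} is an antidirected path in case (1), and a lock in case (2);
- it has exactly one arc at x, and this arc leaves x;
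- it contains e_{i,j}, which is its only arc at v_{i,j+1};
- its vertices other than x and v_{i,j+1} lie in L₁ ∪ … ∪ Lⱼ, with at most four in each layer.

Start with I₀ = {1,…,m} and R_{i,0} = e_{i,0}. If some i ∈ Iⱼ has lᵢ = j, then R_{i,j} is the required subdigraph and we stop. This happens by step j = 2a at the latest, since m > 32a²·2a.

Otherwise v_{i,j+1} ∈ L_{j+1} for every i ∈ Iⱼ. Split these vertices into four classes, according to whether each of e_{i,j} and e_{i,j+1} enters or leaves v_{i,j+1}. Consider a vertex v = v_{i,j+1}, and let U be its class. We try to define R_{i,j+1}.

*Case (1).* If both arcs enter v or both leave v, add e_{i,j+1} to R_{i,j}.

Suppose e_{i,j} enters v and e_{i,j+1} leaves v. If v has an out-neighbour v′ = v_{h,j+1} in U, add the arcs vv′ and e_{i,j+1} to R_{h,j}. Both arcs at v′ enter it, and both arcs at v leave it, so the path is antidirected. The vertices of U with no out-neighbour in U form an independent set. So we fail for at most a vertices of U.

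The remaining class is symmetric, using an in-neighbour in U.

*Case (2).* If one of the two arcs enters v and the other leaves v, add e_{i,j+1} to R_{i,j} as a new block.

Suppose both arcs enter v, and that v is a tail of a switch in D[U]. Let v′ = v_{h,j+1} be the other tail. Add this switch and the arc e_{i,j+1} to R_{h,j} as two new blocks. The lock R_{h,j} meets L_{j+1} only in v′. Each of v and v′ is now a tail of the switch and the head of one single-arc block, and the heads of the switch lie in no other block. So the result is a lock.

The vertices of U that are not tails of any switch in D[U] span no switch. By Lemma 3(2), we fail for fewer than 16a² vertices of U. The class in which both arcs leave is symmetric, using heads in place of tails.

In both cases we fail for at most 32a² indices. The other indices form I_{j+1}, and the subdigraphs constructed have the four listed properties. ∎

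For k ≥ 1 put
$$K(k)=\min\{9ak,\ 5k+128a^3\}.$$

**Lemma 5.** Let X ⊆ F ⊆ V with |X| = k ≥ 1, and suppose κ ≥ |F| + K(k) + 130a³. Then there is a lock T on at most K(k) vertices such that V(T) ∩ F = X and every vertex of X has in-degree zero in T.

*Proof.* Start with the k one-vertex locks given by X. We merge two locks at a time, keeping the locks disjoint and keeping the vertices of X at in-degree zero. By (†), every current lock has a vertex of out-degree zero. New vertices are always chosen outside F and outside the current locks.

Suppose there are at least 16a² locks. Choose vertices u₁, …, u_{16a²} of out-degree zero in different locks, and choose distinct new out-neighbours uᵢ′ of them. By Lemma 3(2), the vertices uᵢ′ span a switch, say with tails u₁′ and u₂′. Add this switch and the arcs u₁u₁′ and u₂u₂′. This merges two locks using four new vertices.

Suppose there are at least two locks but fewer than 16a². Choose vertices x, y of out-degree zero in different locks, and add a lock given by Lemma 4(2). This merges two locks using at most 8a new vertices.

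At every stage the total number of vertices is at most k + 8a(k−1), and also at most k + 4k + 16a²·8a. So it is at most K(k), and the bound on κ makes all the choices possible. ∎

## 4. Closing and absorbing

Given a weighting w, call a vertex v *heavy* if w(v) > 2w(V)/κ. There are at most κ/2 heavy vertices.

The next lemma finds a set of small weight that closes *every* linkage between two given sets into a single cycle.

**Lemma 6.** Let X, Y be disjoint k-subsets of F ⊆ V, where k ≥ 1, and let w be a weighting. Put K = K(k), and suppose κ ≥ 2(|F| + K + 130a³). Then there is W ⊆ V∖F with w(W) ≤ 4Kw(V)/κ and the following property.

For every family 𝒫 of k disjoint paths from Y to X avoiding W, there is a cycle with vertex set W ∪ V(𝒫) that contains every path of 𝒫.

*Proof.* Apply Lemma 5 with the heavy vertices added to F. We obtain a lock T with w(V(T)∖X) ≤ 2Kw(V)/κ.

Let A be the set of vertices of out-degree zero in T. Let B consist of Y and the vertices of V(T)∖X that have in-degree zero in T. By (†), A and B have the same size t ≤ K. They are disjoint, because Y avoids T and T has no isolated vertex outside X.

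Put F′ = F ∪ V(T), so |F′| ≤ κ/2. Pair the vertices of A with those of B arbitrarily. By Menger's theorem, each pair is joined by at least κ/2 internally disjoint paths, directed from A to B, with no internal vertex in F′. For each pair, spread one unit of flow evenly over these paths. Each vertex outside F′ then carries at most 2t/κ ≤ 1 units.

This is a feasible flow for unit supplies on A, unit demands on B, and unit vertex capacities on V∖F′, where no flow may pass through a vertex of F′. Charge w(v) per unit of flow through v ∈ V∖F′. The cost is at most 2tw(V)/κ. By integrality of minimum-cost flows, there is a family ℒ of t disjoint paths from A to B whose internal vertices avoid F′ and have total weight at most 2Kw(V)/κ.

Let W consist of V(T)∖X and the internal vertices of ℒ. It satisfies the weight bound.

Now let 𝒫 be given. In each switch of T choose one of its two perfect matchings. Take the chosen arcs, the single-arc blocks of T, and the arcs of 𝒫 and ℒ. Every vertex of W ∪ V(𝒫) now has in-degree and out-degree one, so these arcs form disjoint cycles. Each cycle meets T, because every path of 𝒫 ends in T and every path of ℒ starts in T.

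Choose the matchings so that the number of cycles is as small as possible. If the two chosen arcs of a switch lay on different cycles, taking the other matching would merge these cycles. Hence all vertices of any one block lie on the same cycle. Since T is weakly connected, all of V(T) lies on one cycle. So there is only one cycle. ∎

**Lemma 7 (absorber).** There is an absolute constant c such that the following holds. Suppose κ ≥ ca³. Let w be a weighting, and let Z ⊆ V satisfy 1 ≤ |Z| ≤ 1600a². Then there is H ⊇ Z with w(H∖Z) ≤ ca³w(V)/κ and the following property.

Let 𝒬 be any family of disjoint paths, possibly empty, each having two distinct ends in Z and no other vertex in H. Then H ∪ V(𝒬) is the vertex set of a cycle.

*Proof.* **The template.** Take a superconcentrator with inputs i(z) and outputs o(z), indexed by z ∈ Z. Define a bipartite graph Γ as follows. It has two vertices u⁺ and u⁻ for each u in Z and for each vertex u of the superconcentrator. Its edges are:

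- u⁺u⁻ for each vertex u of the superconcentrator;
- u⁺v⁻ for each arc uv of the superconcentrator;
- z⁺i(z)⁻ and o(z)⁺z⁻ for each z ∈ Z.

Then Γ has O(a²) vertices and edges and no isolated vertex. It has the following property.

(‡) If S₁, S₂ ⊆ Z have equal size, then Γ − {z⁺ : z ∈ S₁} − {z⁻ : z ∈ S₂} has a perfect matching.

To see this, take |Z|−|S₁| disjoint paths from {i(z) : z ∉ S₁} to {o(z) : z ∉ S₂} in the superconcentrator. Use u⁺v⁻ for each arc uv on these paths, and u⁺u⁻ for each superconcentrator vertex u off the paths. Also use z⁺i(z)⁻ for z ∉ S₁, and o(z)⁺z⁻ for z ∉ S₂.

**Embedding the template.** Put φ(z⁺) = φ(z⁻) = z for z ∈ Z. Let φ map the other vertices of Γ injectively to non-heavy vertices of V∖Z.

For each edge e = u⁺v⁻ of Γ in turn, Lemma 4(1) gives an antidirected path Pₑ whose first arc leaves φ(u⁺) and whose last arc enters φ(v⁻). We choose its internal vertices to avoid the heavy vertices, the image of φ, and the earlier paths. At most κ/2 + O(a³) vertices are ever forbidden, so this is possible for large c.

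Let J be the union of these paths. Then |V(J)| = O(a³). In J, every vertex outside Z has only outgoing arcs or only incoming arcs. Let Y be the set of vertices of the first kind and X the set of the second kind. Every arc of J has an end in X ∪ Y.

Each Pₑ has an odd number of arcs. Its odd-numbered arcs cover each of its vertices exactly once. Its even-numbered arcs cover each internal vertex exactly once and miss both ends.

**Using the template.** Let 𝒬 be any family of disjoint paths, each with two distinct ends in Z and no other vertex in J. Let S₁ be the set of their first vertices and S₂ the set of their last vertices. Take a matching given by (‡). Select the odd-numbered arcs of Pₑ if e is in the matching, and the even-numbered arcs otherwise. Also select all arcs of 𝒬.

Among the selected arcs, each vertex of Y has one outgoing arc and no incoming arc, and the reverse holds for X. Every other vertex of V(J) ∪ V(𝒬) has exactly one of each. A cycle of selected arcs would avoid X ∪ Y. It would therefore use only arcs of 𝒬, which is impossible.

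Thus the selected arcs form disjoint paths from Y to X with vertex set exactly V(J) ∪ V(𝒬). Taking 𝒬 empty shows that |X| = |Y| = k for some k ≥ 1.

We have K(k) ≤ 5k + 128a³ = O(a³). Apply Lemma 6 with F = V(J), and put H = V(J) ∪ W. If 𝒬 is as in the statement, the paths just constructed avoid W, so Lemma 6 gives the required cycle. Finally, V(J)∖Z has no heavy vertex, so w(H∖Z) = O(a³w(V)/κ). ∎

## 5. Hamilton cycles and other long cycles

In general no set of bounded size dominates D, even when D is a tournament. We therefore dominate in two steps. A weighting records how much of the intermediate set we can afford to lose.

**Lemma 8.** There are disjoint sets Z, M ⊆ V and a function q: V → [0,1] such that:

1. 1 ≤ |Z| ≤ 1600a² and q(V) ≤ 800a²;
2. every v ∈ M satisfies |N^±(v) ∩ Z| ≥ 4a;
3. every v ∉ Z satisfies q(N^±(v) ∩ (Z ∪ M)) ≥ 5a.

*Proof.* Start with p ≡ 0 and repeat the following step 200a times. Apply Lemma 3(1) to S = {v : p(v) < 1}, extend the resulting function by zero, and add it to p.

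At the end, p(V) ≤ 800a² and p < 2 everywhere. If p(v) < 1, then v belonged to S in every round, so p(N^±(v)) ≥ 200a − 1. Put q = min(1,p). Since q ≥ p/2,
$$q(N^\pm(v))\ge 99a\qquad\text{whenever } q(v)<1.$$

Put each vertex v into Z independently with probability q(v). Call v *bad* if v ∉ Z and v has fewer than 4a in-neighbours in Z or fewer than 4a out-neighbours in Z. A vertex with q(v) = 1 is never bad. By the Chernoff bound, any other vertex is bad with probability at most 2e^{−12a}.

The expected q-weight of the bad vertices is therefore at most 1600a²e^{−12a} < 1/10. Also E|Z| ≤ 800a². By Markov's inequality, there is an outcome in which |Z| ≤ 1600a² and the bad vertices have total q-weight at most 1.

Let M be the set of vertices outside Z that are not bad. Then (2) holds. Every v ∉ Z has q(v) < 1, so (3) follows from 99a − 1 ≥ 5a. Finally, (2) and (3) together force Z to be nonempty. ∎

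From now on we assume κ ≥ Ca⁴, where C is a sufficiently large absolute constant. In particular n > Ca⁴.

**Proposition 9.** D has a cycle of every length ℓ with n/(24a) ≤ ℓ ≤ n.

*Proof.* Take Z, M and q from Lemma 8. Put w(v) = q(v) + a²/n, so that w(V) ≤ 801a². Lemma 7 gives a set H ⊇ Z with
$$w(H\setminus Z)\le 801c\,a^5/\kappa\le a/48.$$
Hence q(H∖Z) ≤ a and |H| ≤ 1600a² + n/(48a) ≤ n/(24a).

Put M′ = M∖H. By Lemma 8(3) and q ≤ 1, every vertex outside Z has at least 4a in-neighbours and at least 4a out-neighbours in Z ∪ M′.

First let U ⊆ M′. Partition U into at most a paths. By Lemma 8(2), we can extend each path at both ends by vertices of Z, all distinct. By Lemma 7, H ∪ U is the vertex set of a cycle. This gives all lengths from |H| to |H| + |M′|.

Now let U ⊆ V∖(H ∪ M′). Partition U into at most a paths, and extend each at both ends by vertices of Z ∪ M′, all distinct. Partition the unused part of M′ into at most a further paths. We now have at most 2a disjoint paths covering U ∪ M′. Their ends lie in Z ∪ M′, and they have no internal vertex in H.

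Whenever one of these paths starts in M′, prepend an unused in-neighbour from Z. Whenever one ends in M′, append an unused out-neighbour from Z. At most 4a vertices of Z are used in total, including those chosen earlier, so Lemma 8(2) makes this possible.

By Lemma 7, H ∪ M′ ∪ U is the vertex set of a cycle. This gives all lengths from |H| + |M′| to n. ∎

The case ℓ = n already proves f₀(a) ≤ Ca⁴.

## 6. Shorter cycles

We write dist(u,v) for the length of a shortest path from u to v.

**Lemma 10.** Every nonempty digraph G with α(G) ≤ a has a vertex x such that dist(y,x) ≤ 2a for every out-neighbour y of x.

*Proof.* Call an arc xy *long* if dist(y,x) > 2a. If the lemma fails, every vertex has a long outgoing arc, so there is a cycle x₀x₁…x_r x₀ of long arcs.

Among the arcs xⱼxᵢ of G with 0 ≤ i < j ≤ r, choose one with j − i minimal. Such arcs exist, since x_r x₀ is one. Every arc of G[{x_{i+1},…,xⱼ}] then goes from a smaller index to a larger one. So a shortest path from x_{i+1} to xⱼ in this subdigraph is induced in the underlying graph, and has at most 2a vertices.

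Adding the arc xⱼxᵢ gives dist(x_{i+1},xᵢ) ≤ 2a. This contradicts the fact that xᵢx_{i+1} is long. ∎

**Proof of Theorem 1.** By Proposition 9, it remains to treat the following three ranges of ℓ.

**Range 1: 2a+1 ≤ ℓ ≤ 6a.**

Take x from Lemma 10. For some j with 1 ≤ j ≤ 2a, the set U = {y ∈ N⁺(x) : dist(y,x) = j} has at least κ/(2a) ≥ aℓ vertices. So D[U] contains a path P on exactly ℓ − j ≥ 1 vertices.

A shortest path from the last vertex of P to x contains no other vertex of U, since its later vertices are closer to x. This path, P, and the arc from x to the first vertex of P form a cycle of length ℓ.

**Range 2: 6a ≤ ℓ ≤ n/(2¹¹a³).**

Put ρ = ⌊(ℓ−2)/(2a+1)⌋, so that ρ ≥ ℓ/(9a). Let G be the digraph on V with an arc uv whenever 1 ≤ dist_D(u,v) ≤ ρ. Then α(G) ≤ a. Apply Lemma 10 to G to obtain x, and put S = {v : dist_D(x,v) ≤ ρ}. For all u, v ∈ S,
$$\operatorname{dist}_D(v,u)\le \operatorname{dist}_D(v,x)+\operatorname{dist}_D(x,u)\le 2a\rho+\rho\le \ell-2.$$

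If S ≠ V, then for each j = 1, …, ρ the vertices at distance j from x separate x from V∖S. Hence |S| ≥ min(n, κρ) ≥ 2¹¹a³ℓ. By Lemma 3(3), D[S] contains a fan (u,M,v) with |M| ≥ 2aℓ.

Let P be a shortest path from v to u, so |V(P)| ≤ ℓ − 1. The set M∖V(P) has at least aℓ vertices, so it contains a path on exactly ℓ − |V(P)| vertices. Placing this path between u and v closes P into a cycle of length ℓ.

**Range 3: n/(2¹¹a³) ≤ ℓ ≤ n/(24a).**

Put b = ⌈n/(2¹¹a²)⌉ and s = ⌈2aℓ/b⌉. Since b ≤ aℓ, we have 2aℓ ≤ sb ≤ 3aℓ. Therefore
$$s\le 3\cdot2^{11}a^3\ell/n\le 2^8a^2\qquad\text{and}\qquad s(b+2)\le 9a\ell\le n/2.$$
By Lemma 3(3), we can greedily find s vertex-disjoint fans (uᵢ,Mᵢ,vᵢ) with |Mᵢ| = b. Choose mᵢ ∈ Mᵢ for each i.

Apply Lemma 6 with w ≡ 1, Y = {u₁,…,u_s}, X = {v₁,…,v_s} and F = X ∪ Y ∪ {m₁,…,m_s}. Its hypothesis holds because |F| + K(s) = O(a³). We obtain a cycle Q containing all the paths uᵢmᵢvᵢ. Since K(s) ≤ 9as,
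$$|V(Q)|\le 3s+\frac{36asn}{\kappa}\le\frac{39asn}{\kappa}\le\frac{117\cdot 2^{11}a^4}{\kappa}\,\ell\le\ell .$$

Put Uᵢ = (Mᵢ∖V(Q)) ∪ {mᵢ}, and let pᵢ be the largest number of vertices on a path in D[Uᵢ]. Then
$$\sum_i p_i\ge\frac1a\sum_i|U_i|\ge\frac{2a\ell-\ell}{a}\ge\ell .$$
Independently for each i, we may replace mᵢ on Q by a path in D[Uᵢ] with any number of vertices from 1 to pᵢ. This gives cycles of all lengths from |V(Q)| to |V(Q)| − s + Σpᵢ. This interval contains ℓ. ∎

**Proof of Corollary 2.**

(1) Given distinct vertices x and y, delete both and add a new vertex with out-neighbourhood N⁺(x)∖{y} and in-neighbourhood N⁻(y)∖{x}. The new digraph is (17Ca⁴−2)-strong, and hence C(2a)⁴-strong. Its independence number is at most a+1 ≤ 2a. By Theorem 1 it has a Hamilton cycle, which yields a Hamilton path of D from x to y.

(2) Since α(D) ≤ α₂(D), Theorem 1 gives all lengths from 2a+1 to n. The undirected graph of 2-cycles has independence number at most a, so it has a vertex x of degree at least n/a − 1 ≥ 2a². By Gallai–Milgram, N⁺(x) ∩ N⁻(x) contains a path on 2a vertices. Its initial segments, together with x, give all lengths from 2 to 2a+1. ∎
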